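# The Erdős similarity conjecture for uncountable sets and for sumsets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured that for every infinite set of reals, some set of positive measure contains no affine copy of it. We prove this for every uncountable set and for every sum of two infinite sets, in all dimensions. For each Cantor set we construct a null set that meets all its affine images, and even all its $C^{1,\alpha}$-diffeomorphic images. This settles the Cantor set problem of Gallagher, Lai and Weber and a stronger conjecture of Jung and Lai. The result on sums improves Bourgain's theorem on triple sums. We also show that the Cantor set theorem fails for $C^1$ maps.

## 1. Introduction

Call $A\subset\mathbb R^d$ *universal* if every measurable set of positive Lebesgue measure contains an image of $A$ under an invertible affine map. Finite sets are universal by the Lebesgue density theorem. This is the Steinhaus property, whose approximate form Fraser and Yu [FY] characterised using Assouad dimension and weak tangents. Erdős [Er] conjectured in 1974 that no infinite subset of $\mathbb R$ is universal. Unbounded sets are trivially not universal.

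### Previous results

**Sequences.** Falconer [Fa] and Eigen [Ei] proved the conjecture for decreasing null sequences with $a_{n+1}/a_n\to1$, and Kolountzakis [K1] gave a more general criterion. In 2026 OpenAI [O] proved it for geometric sequences. Jiang and Xi [JX] extended this to sequences with $a_{n+1}/a_n$ bounded below.

**Uncountable sets.** The conjecture has remained open even for Cantor sets, a case raised by Gallagher, Lai and Weber [GLW]. Svetic [Sv] asked whether an uncountable set can always be avoided by a set of *full* measure. Jung and Lai conjectured that for each perfect $K\subset\mathbb R$ there is a null set $N$ with $K+\lambda N=\mathbb R$ for all $\lambda\ne0$; see [JLM, §3]. For a single $\lambda$ this is a theorem of Erdős, Kunen and Mauldin [EKM].

Non-universality was known for:

- Cantor sets of positive thickness [GLW] or positive Hausdorff dimension (see [JLM]), and certain thinner ones [K2];
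- Borel sets of logarithmic Hausdorff dimension greater than 1 or logarithmic packing dimension greater than 2 [SY];
- sets supporting a Rajchman measure [IKMRY].

For arbitrary Cantor sets, the known results exclude only almost every copy [K1, SY, MS].

**Sumsets.** Bourgain [Bo] proved in 1987 that a sum of *three* infinite sets is not universal. For two summands this was known under growth conditions, for instance when one summand is geometric [K1, MIKRY].

### New results

A *modulus* is a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(0+)=0$. A $C^1$ map $g$ is $C^{1,\omega}$ if $\|Dg(x)-Dg(y)\|=O(\omega(\|x-y\|))$ on each compact subset of its domain. The single choice $\omega(r)=1/\log(e+1/r)$ covers all $C^{1,\alpha}$ maps for all $\alpha>0$.

**Theorem A.** *Let $K\subset\mathbb R^d$ be a nonempty perfect set and let $\omega$ be a modulus. There is a $\sigma$-compact null set $N\subset\mathbb R^d$ with the following property. If $U$ is open, $g:U\to\mathbb R^d$ is $C^{1,\omega}$, and $Dg$ is invertible at some point of $K\cap U$, then $g(K\cap U)$ meets $N$.*

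Taking $g(a)=(x-a)/\lambda$ proves the Jung–Lai conjecture. When $d=1$, the set $N$ also meets every nonconstant polynomial image of $K$; compare [BY].

Every uncountable analytic set contains a perfect set, so Theorem A answers Svetic's question for analytic sets, and in particular for Borel sets. Some such restriction is needed. Under the continuum hypothesis there are Sierpiński sets, and these uncountable sets can be translated off any null set [Pa].

Erdős's own question needs no such restriction. For closed $X$, put $X^{(0)}=X$ and let $X^{(h+1)}$ be the set of accumulation points of $X^{(h)}$. As in [FY], a *weak tangent* of a compact set $X$ is a Hausdorff limit of sets $T_k(X)\cap\overline{B(0,1)}$, where the $T_k$ are similarities.

**Theorem B.** *Let $A\subset\mathbb R^d$ be bounded. Suppose that for each $h$ there is a set $X$, either $\overline A$ or a weak tangent of $\overline A$, with $X^{(h)}\ne\varnothing$. Then for each modulus $\omega$ and each $\varepsilon>0$, some open set of measure less than $\varepsilon$ meets $g(A)$ for every $C^{1,\omega}$ diffeomorphism $g$ of $\mathbb R^d$.*

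*In particular, no uncountable set is universal. The closure of a universal set and all its weak tangents are countable, with uniformly bounded finite Cantor–Bendixson rank.*

**Theorem C.** *Let $A,C\subset\mathbb R^d$ be bounded infinite sets and let $\varepsilon>0$. Some open set of measure less than $\varepsilon$ meets $f(A)+g(C)$ for all bi-Lipschitz maps $f:A\to\mathbb R^d$ and $g:C\to\mathbb R^d$.*

*In particular, no sum of two infinite sets is universal. More generally, a set is not universal if it contains sums $U+V$ with $\min(\#U,\#V)$ arbitrarily large.*

Neither the regularity hypothesis in Theorems A and B nor the unbounded rank in Theorem B can be dropped.

**Theorem D.** *There are a Cantor set $K_\infty\subset\mathbb R$ and compact sets $K_r\subset\mathbb R$ with $K_r^{(r)}\neq\varnothing$, for $r=1,2,\dots$, such that every measurable set of positive measure contains*

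1. *the image of $K_\infty$ under a $C^1$ diffeomorphism of $\mathbb R$;*
2. *for each finite $r$, the image of $K_r$ under a $C^\infty$ diffeomorphism of $\mathbb R$.*

We do not prove the full conjecture, which remains open for sequences such as $1/n!$. By Theorem D, a proof of the full conjecture would have to distinguish affine maps from smooth ones.

### The idea behind Theorems A and B

Suppose a pattern consists of two tiny clusters, and all copies of each cluster can be hit by a set of density $p$. If the dilation is known, there is a periodic set of density about $1/2$ that always contains one of the clusters. Place independent hitting sets for both clusters inside it. The resulting density is about $p-p^2/2$, the recursion for a critical branching process.

If the dilation is only known to lie in an interval, this construction has an extra cost. We bound that cost by the failure of the optimal density to be additive under subdivision of the interval. For short intervals the failure is too small to offset the quadratic gain, so the optimal density is zero. Nothing in the argument depends on how small the clusters are.

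### Conventions

We write $|S|$ for the Lebesgue measure of a set $S$. A *random set* $B$ in $\mathbb R^d$ is a product-measurable subset of $\Omega\times\mathbb R^d$, where $\Omega$ is a probability space. Its *intensity* is $\sup_y\mathbb P(y\in B)$. We say that $B$ *meets* a set if every outcome of $B$ does.

Fubini's theorem and outer regularity give the following fact.

**(R)** If $B$ has intensity at most $q>0$ and $W$ is a cube, then some open set of measure less than $2q|W|$ meets every subset of $W$ that $B$ meets.

## 2. Hitting binary trees

A *scale system of depth $h$* is a family $\rho=(\rho_v)$ of positive numbers indexed by the binary words of length less than $h$. For $t,\eta>0$, a *$(t,\eta)$-copy* of $\rho$ is a family of reals $(y_w)$, indexed by the binary words of length $h$, such that
$$|y_{v1w'}-y_{v0w}-t\rho_v|\le\eta\rho_v \tag{2.1}$$
whenever $v0w$ and $v1w'$ have length $h$.

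**Theorem 2.1.** *For every compact interval $J\subset(0,\infty)$ and every $q>0$ there are $h\ge 0$ and $\eta>0$ with the following property.*

**(P)** *For every scale system $\rho$ of depth $h$, some random set in $\mathbb R$ of intensity at most $q$ meets every $(t,\eta)$-copy of $\rho$ with $t\in J$.*

Let $p(J)$ be the infimum of those $q$ for which (P) holds with some $h,\eta$. We must show that $p(J)=0$.

Property (P) always holds for $q=1$. It persists when $\eta$ decreases. It also persists when $h$ increases, because $(y_{w0})_w$ is a copy of the truncated system. Taking unions of random sets therefore gives
$$p([\alpha,\gamma])\le p([\alpha,\beta])+p([\beta,\gamma]). \tag{2.2}$$
Dividing a $(\lambda t,\eta)$-copy by $\lambda>0$ gives a $(t,\eta/\lambda)$-copy, and dilation preserves intensity. Hence
$$p(\lambda J)=p(J). \tag{2.3}$$

**Lemma 2.2.** *Divide $J=[1,1+\varepsilon]$ into $n$ closed intervals $J_1,\dots,J_n$ of equal length. Then*
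$$p(J)^2+\varepsilon\,p(J)\le\varepsilon\Big(1+\frac1n\Big)\sum_{i=1}^n p(J_i). \tag{2.4}$$

*Proof.* Write $\beta=1+\varepsilon$ and $J_i=[\alpha_i,\beta_i]$. Put
$$S_i=[\alpha_i-\beta,0]\cup[1,\beta_i],\qquad\text{so that}\qquad |S_i|=\varepsilon+\varepsilon/n.$$
Fix $\delta>0$, and let $q=\min(1,p(J)+\delta)$ and $q_i=p(J_i)+\delta$. Choose $h$ and $\eta\le\delta/2$ so that (P) holds for $(J,q)$ and for every $(J_i,q_i)$.

Let $\rho$ be a scale system of depth $h+1$. After a dilation we may assume $\rho_\varnothing=1$. Its halves $\rho^0=(\rho_{0v})$ and $\rho^1=(\rho_{1v})$ have depth $h$. Use (P) to choose independent random sets

- $L$, for the system $\rho^0$ and the pair $(J,q)$;
- $R$, for the system $\rho^1$ and the pair $(J,q)$;
- $R_i$, for the system $\rho^1$ and the pair $(J_i,q_i)$.

Let $\theta$ be uniform on $[0,2\beta)$ and independent of these. For $S\subset\mathbb R$ write
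$$S^*=\theta+S+[-\delta,\delta]+2\beta\mathbb Z,$$
and define
$$B=\big(L\cap[0,\beta]^*\big)\cup\big(R\cap[0,1]^*\big)\cup\bigcup_{i=1}^n\big(R_i\cap S_i^*\big).$$

We claim that $B$ meets every $(t,\eta)$-copy $(y_w)$ of $\rho$ with $t\in J$. Put $y=y_{0\cdots0}$. By (2.1), the left half $(y_{0w})$ lies within $2\eta$ of $y$, and the right half $(y_{1w})$ lies within $\eta$ of $y+t$. These halves are $(t,\eta)$-copies of $\rho^0$ and $\rho^1$.

Suppose first that $y-\theta\in[0,\beta]$ modulo $2\beta$. Then the left half lies in $[0,\beta]^*$. It meets $L$, and so it meets $B$.

Otherwise $y-\theta\in[-\beta,0]$ modulo $2\beta$. Choose $i$ with $t\in J_i$. Then, modulo $2\beta$,
$$y+t-\theta\in[\alpha_i-\beta,\beta_i]=[0,1]\cup S_i.$$
So the right half lies entirely in $[0,1]^*$ or entirely in $S_i^*$. It meets both $R$ and $R_i$, so in either case it meets $B$. This proves the claim.

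To bound the intensity, note that
$$B= \big((L\cup R)\cap[0,1]^*\big)\cup\big(L\cap[1,\beta]^*\big)\cup\bigcup_i\big(R_i\cap S_i^*\big).$$
By independence, $L\cup R$ has intensity at most $2q-q^2$. Also $S^*$ has intensity at most $|S+[-\delta,\delta]|/(2\beta)$. The resulting bound on the intensity of $B$ does not depend on $\rho$, so
$$2\beta\,p(J)\le(1+2\delta)(2q-q^2)+(\varepsilon+2\delta)q+\Big(\varepsilon+\frac\varepsilon n+4\delta\Big)\sum_iq_i.$$
Let $\delta\to0$ and rearrange. ∎

*Proof of Theorem 2.1.* Put $\varphi(s)=p([1,e^s])$ for $s>0$. By (2.3), $p([\alpha,\beta])=\varphi(\log(\beta/\alpha))$. By (2.2), $\varphi$ is subadditive. The case $n=1$ of (2.4) gives $\varphi(s)\le e^s-1$.

Subadditivity gives $\varphi(s)/s\le\varphi(s/k)/(s/k)$ for every integer $k\geq 1$. Consequently
$$c:=\sup_{s>0}\frac{\varphi(s)}s=\limsup_{s\to0}\frac{\varphi(s)}s\le1.$$
For $J=[1,e^s]$, the sum in (2.4) is at most $cs$. Letting $n\to\infty$ and dividing by $s^2$, we obtain
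$$\Big(\frac{\varphi(s)}s\Big)^2\le\frac{e^s-1}{s}\Big(c-\frac{\varphi(s)}s\Big).$$
Let $s\to0$ along a sequence with $\varphi(s)/s\to c$. This gives $c^2\le0$, so $\varphi$ vanishes identically. ∎

## 3. Proofs of Theorems A and B

An *$(h,\eta)$-tree* in $\mathbb R^d$ is a family of points $(a_w)$, indexed by the binary words of length $h$, for which there are nonzero vectors $u_v$ satisfying
$$\|a_{v1w'}-a_{v0w}-u_v\|\le\eta\|u_v\|$$
whenever $v0w$ and $v1w'$ have length $h$. A set is *infinitely branching* if it contains an $(h,\eta)$-tree for every $h$ and every $\eta>0$.

**Lemma 3.1.** *If $X$ is closed and $a\in X^{(h)}$, then for every $\eta>0$ each open neighbourhood of $a$ contains an $(h,\eta)$-tree in $X$. Every set $A$ as in Theorem B is infinitely branching.*

*Proof.* The first assertion is trivial for $h=0$. For $h\ge1$, choose $b\in X^{(h-1)}\setminus\{a\}$ in the neighbourhood. By induction, the neighbourhood contains $(h-1,\eta)$-trees in $X$ within distance $\eta\|b-a\|/2$ of $a$ and of $b$. Join them, taking $u_\varnothing=b-a$.

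Similarities preserve $(h,\eta)$-trees, and a sufficiently small perturbation of an $(h,\eta)$-tree is an $(h,2\eta)$-tree. So trees in $\overline A$ or in its weak tangents give trees in $A$. ∎

**Lemma 3.2.** *Let $A$ be bounded and infinitely branching. For all $h$ and $\eta>0$, the set $A$ contains $(h,\eta)$-trees of arbitrarily small diameter whose vectors $u_v$ are positive multiples of a single unit vector.*

*Proof.* We may assume $\eta\le1/5$. Each half of a tree then has diameter at most $2\eta/(1-\eta)\le1/2$ times that of the whole tree. We can therefore make the diameter small by starting with a deeper tree and repeatedly passing to a half.

To align the vectors we use the usual Ramsey argument for trees. Partition the unit sphere into $k$ sets of diameter at most $\eta/2$. Take a $(kh,\eta/2)$-tree, and colour each node $v$ by the set containing $u_v/\|u_v\|$.

A *subtree* of depth 0 is a leaf. A subtree of depth $j+1$ consists of a node $v$ and two subtrees of depth $j$, one below $v0$ and one below $v1$. For a coloured tree $T$, let $h_i(T)$ be the greatest depth of a subtree whose internal nodes all have colour $i$.

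We claim that $\sum_ih_i(T)$ is at least the depth of $T$. Suppose the root has colour $c$, and let $T'$ be a half on which $h_c$ is smallest. Then $h_c(T)\ge h_c(T')+1$, and $h_i(T)\ge h_i(T')$ for every $i$. The claim follows by induction.

Our tree therefore has a monochromatic subtree of depth $h$. Choose a unit vector $e$ of that colour. The leaves of the subtree form an $(h,\eta)$-tree with vectors $\|u_v\|e$. ∎

For an open ball $V$ and an integer $n\ge1$, let $\mathcal G(V,n)$ be the set of $C^1$ maps $g:V\to\mathbb R^d$ satisfying
$$\|g(x)\|\le n,\qquad \frac{\|u\|}n\le\|Dg(x)u\|\le n\|u\|,\qquad\|Dg(x)-Dg(y)\|\le n\,\omega(\|x-y\|)$$
for all distinct $x,y\in V$ and all $u\in\mathbb R^d$. These maps are $n$-Lipschitz.

**Proposition 3.3.** *If $A\subset V$ is infinitely branching, then there are compact sets of arbitrarily small measure that meet $g(A)$ for every $g\in\mathcal G(V,n)$.*

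*Proof.* Let $q>0$. Apply Theorem 2.1 with $J=[1/(n\sqrt d),\,n+1]$ to obtain $h$ and $\eta\le1$. Put $\eta'=\eta/(3n)$.

By Lemma 3.2, $A$ contains an $(h,\eta')$-tree $(a_w)$ with vectors $\rho_ve$, where $\rho_v>0$ and $\|e\|=1$. Let $a$ be one of its points. We take the tree so small that $\|Dg(x)-Dg(a)\|\le\eta'$ on its convex hull for every $g\in\mathcal G(V,n)$. For each such $g$,
$$\|g(a_{v1w'})-g(a_{v0w})-\rho_vDg(a)e\|\le2\eta'\rho_v+n\eta'\rho_v\le\eta\rho_v.$$
There are a coordinate $i$ and a sign $\sigma$ such that $t=\sigma(Dg(a)e)_i\in J$. Thus $(\sigma g_i(a_w))_w$ is a $(t,\eta)$-copy of $\rho$ contained in $[-n,n]$.

By (P) and (R), some open set $G\subset\mathbb R$ with $|G|<4nq$ meets every $(t,\eta)$-copy of $\rho$ in $[-n,n]$ with $t\in J$. These copies form a compact subset of $\mathbb R^{2^h}$. Exhausting $G$ by open sets with compact closure in $G$, we find a compact $F_0\subset G$ that meets all of them.

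The compact set
$$F=\{y\in[-n,n]^d:\ y_i\in F_0\cup(-F_0)\text{ for some }i\}$$
meets every $g(A)$, and $|F|\le4d(2n)^dq$. ∎

*Proof of Theorem B.* Fix an open ball $V\supset A$. Every $C^{1,\omega}$ diffeomorphism restricts to a member of some $\mathcal G(V,n)$. Lemma 3.1 and Proposition 3.3 give a hitting set of measure less than $\varepsilon2^{-n-1}$ for each $n$. Their union lies in an open set of measure less than $\varepsilon$.

The remaining assertions follow because an uncountable closed set $X$ contains a nonempty perfect set, and hence has $X^{(h)}\neq\varnothing$ for all $h$. ∎

*Proof of Theorem A.* Each map in the statement restricts to a member of $\mathcal G(V,n)$ for some $n$ and some rational ball $V\subset U$ meeting $K$. There are countably many such pairs $(V,n)$. Fix one, and fix a nonempty compact perfect set $K'\subset K\cap V$. It suffices to find a compact null set meeting $g(K')$ for all $g\in\mathcal G(V,n)$.

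We construct numbers $s_k>0$ and compact sets $F_k$, starting with $s_1=1$. Given $s_k$, cover $K'$ by finitely many open balls of diameter $s_k$ that meet $K'$. By Lemma 3.1, each intersects $K'$ in an infinitely branching set. Apply Proposition 3.3 to each intersection and take the union. This gives a compact $F_k$ with $|F_k|<1/k$ such that:

> for every $g\in\mathcal G(V,n)$ and $a\in K'$, there is $a'\in K'$ with $\|a'-a\|\le s_k$ and $g(a')\in F_k$.

Choose $s_{k+1}\le s_k/2$ so small that the closed $2ns_{k+1}$-neighbourhood $F_k'$ of $F_k$ still has measure less than $1/k$. Then $\bigcap_kF_k'$ is compact and null.

Given $g$, choose successively $a_k\in K'$ with $g(a_k)\in F_k$ and $\|a_{k+1}-a_k\|\le s_{k+1}$. These points converge to some $a\in K'$ with $\|a-a_k\|\le2s_{k+1}$. Hence $g(a)\in F_k'$ for every $k$. ∎

## 4. Sumsets

In this section $\|\cdot\|$ is the maximum norm. A map is *$L$-bi-Lipschitz* if it multiplies every distance by a factor in $[1/L,L]$.

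**Proposition 4.1.** *For all $d$, $L\ge1$ and $q\in(0,1)$ there is $n_0$ with the following property. If $U,V\subset\mathbb R^d$ each have at least $n_0$ points, then some random set of intensity at most $q$ meets $f(U)+g(V)$ for all $L$-bi-Lipschitz maps $f:U\to\mathbb R^d$ and $g:V\to\mathbb R^d$.*

The hitting set will locally consist of thin periodic slabs whose frequency varies with position. One summand is used to move to a place where the frequency suits the other summand. The high digits of the frequency are chosen first, so that later choices do not disturb earlier ones.

We borrow from [O] the idea of labelling a point by the first test it passes, and of repeating the tests so that a rare default event eventually occurs. Adding the exceptional base points to the hitting set goes back to [K1].

*Proof.* **Parameters.** Put $\Lambda=L^2$. Choose integers $k\ge9/q$ and $Q\ge3d\Lambda k$. Let
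$$\Gamma=\{0,1/Q,\dots,1\}^d,\qquad M=(\#\Gamma)^k,$$
and identify $\{1,\dots,M\}$ with $\Gamma^k$. Choose an integer $D$, and then $0<\eta\le1/Q$, such that
$$\big(1-(\Lambda+1)^{-dM}\big)^D\le q/3,\qquad 4dDM\eta\le q/3.$$

**Scales.** Put $r=DM$, which is at least $Dk$. Every sufficiently large finite set contains points $u_0,\dots,u_{2r}$ whose distances $\|u_j-u_0\|$, for $j\geq1$, are positive and decrease by a factor $\eta$ or smaller at each step.

To see this, use the pigeonhole principle to find nested subsets $U_1\supset\dots\supset U_{2r}$, each with at least two points, such that $\operatorname{diam}U_{j+1}\le\frac\eta2\operatorname{diam}U_j$. Choose $u_0\in U_{2r}$, and choose $u_j\in U_j$ at distance at least $\frac12\operatorname{diam}U_j$ from $u_0$. The number of points needed depends only on $d,r,\eta$, and this defines $n_0$.

Do this in both $U$ and $V$. By symmetry, assume that the $r$th distance in $V$ is at least the $r$th distance in $U$. Keep the first $DM$ distances from $V$ and the last $Dk$ from $U$. After relabelling, the numbers
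$$\gamma_n=\|v_n-v_0\|/L,\qquad \alpha_j=\|u_j-u_0\|/L$$
satisfy
$$\gamma_1>\dots>\gamma_{DM}>\alpha_{Dk}>\dots>\alpha_1,$$
with each term at most $\eta$ times the preceding one. Put $\gamma_{DM+1}=\alpha_{Dk}$.

**The random set.** For $1\le n\le DM$, let $H_n$ be independent uniformly random translates of the periodic sets
$$[0,\gamma_n)^d+(\Lambda+1)\gamma_n\mathbb Z^d.$$
Looking at a largest coordinate of $z$ shows that
$$x\in H_n,\quad\gamma_n\le\|z\|\le\Lambda\gamma_n\quad\Longrightarrow\quad x+z\notin H_n. \tag{4.1}$$

For $1\le b\le D$, *stage $b$* consists of the sets $H_{(b-1)M+i}$ with $1\le i\le M$. The *$b$th label* of a point $y$ is the least such $i$ with $y\notin H_{(b-1)M+i}$, or $1$ if there is none. Regard this label as an element of $\Gamma^k$, and call its entries $\lambda_j(y)$, for $(b-1)k<j\le bk$. Define
$$\nu(y)=\sum_{j=1}^{Dk}\frac{\lambda_j(y)}{\alpha_j}.$$
Let $\theta$ be uniform on $[0,1)$ and independent of the $H_n$. Put $B=B_1\cup B_2\cup B_3$, where

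- $B_1$ is the set of points that lie outside at least one set of every stage;
- $B_2$ is the set of points at distance at most $\Lambda\gamma_{n+1}$ from $\partial H_n$ for some $n$;
- $B_3=\{y:\ \nu(y)\cdot y+\theta\in[0,3/k]+\mathbb Z\}$.

The choice of $D$ bounds the intensity of $B_1$ by $q/3$. The boundary $\partial H_n$ lies in two hyperplanes per period in each coordinate direction, so $B_2$ has intensity at most $4dDM\eta\le q/3$. The intensity of $B_3$ is $3/k\le q/3$.

**Hitting.** Fix any outcome and any $L$-bi-Lipschitz $f,g$. Put
$$x=f(u_0)+g(v_0),\qquad s_j=f(u_j)-f(u_0),\qquad z_n=g(v_n)-g(v_0).$$
Then $\alpha_j\le\|s_j\|\le\Lambda\alpha_j$ and $\gamma_n\le\|z_n\|\le\Lambda\gamma_n$. The points $x$, $x+z_n$ and $x+z_n+s_j$ belong to $f(U)+g(V)$. Assume that none lies in $B_1\cup B_2$. We find one in $B_3$.

Since $x\notin B_1$, the point $x$ lies in every set of some stage $b$. Put $\lambda_j=\lambda_j(x)$ for $j\le(b-1)k$. For $j=(b-1)k+1,\dots,bk$ in turn, choose $\lambda_j\in\Gamma$ so that
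$$\operatorname{dist}\Big(\sum_{l\le j}\frac{\lambda_l\cdot s_j}{\alpha_l}-\frac jk,\ \mathbb Z\Big)\le\frac\Lambda Q. \tag{4.2}$$
This is possible: varying $\lambda_j$ in a coordinate where $s_j$ is largest makes the last term run through an arithmetic progression of step at most $\Lambda/Q$ and total length at least 1.

These $k$ choices form a label $i$. Put $n=(b-1)M+i$ and $y=x+z_n$. Since $x\notin B_2$, the points $x$ and $y$ belong to the same sets $H_m$ with $m<n$. By (4.1), $y\notin H_n$. Thus the first $b-1$ labels of $y$ are those of $x$, and its $b$th label is $i$. In other words, $\lambda_j(y)=\lambda_j$ for all $j\le bk$.

Whatever the later labels are, we have
$$\sum_{l>j}\frac{|\lambda_l(y)\cdot s_j|}{\alpha_l}\le d\Lambda(\eta+\eta^2+\cdots)\le\frac{2d\Lambda}Q.$$
With (4.2), this shows that $\nu(y)\cdot s_j$ is within $1/k$ of $j/k$ modulo 1, for $(b-1)k<j\le bk$. Every closed arc of length $3/k$ in $\mathbb R/\mathbb Z$ therefore contains one of these $k$ numbers.

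Finally, $y\notin B_2$ implies that $\nu(y+s_j)=\nu(y)$ for all $j$. Hence some $y+s_j$ lies in $B_3$. ∎

*Proof of Theorem C.* For each integer $L\ge1$, Proposition 4.1 and (R) give an open set of measure less than $\varepsilon2^{-L}$ that meets every set $f(A)+g(C)\subset[-L,L]^d$ with $f,g$ both $L$-bi-Lipschitz. Take the union over $L$.

For the last assertion we may assume the set is bounded. Argue in the same way, choosing a sufficiently large sum $U+V$ for each $L$ and writing $x+T(U+V)=(x+TU)+TV$. ∎

## 5. Proof of Theorem D

After passing to a subset and translating, it suffices to embed our patterns in a given compact set $E\subset[0,1)$ with $|E|>0$.

### A translation estimate

Let $f_j$ be the function equal, on each dyadic interval of length $2^{-j}$, to the density of $E$ in that interval. Put
$$\psi_j=\sqrt{f_j},\qquad \Phi_j=\int f_j\log f_j\in[-1/e,0].$$
Integrating the elementary inequality $(\sqrt u-\sqrt v)^2\le u\log(u/v)-u+v$ gives
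$$\|\psi_j-\psi_k\|_2^2\le\Phi_j-\Phi_k\qquad(k\le j). \tag{5.1}$$
Let $\Delta_0=\psi_0$ and $\Delta_l=\psi_l-\psi_{l-1}$. By (5.1), $\sum_l\|\Delta_l\|_2^2<\infty$. Young's convolution inequality then shows that the numbers
$$e_j=\Big(\sum_{l=0}^j2^{(l-j)/2}\|\Delta_l\|_2\Big)^2$$
are summable.

**Lemma 5.1.** *Let $0\le k\le j$, let $F\subset E$ be compact, and put*
$$X=\{x\in E:\operatorname{dist}(x+2^{-k},F)>2^{1-j}\}.$$
*Then*
$$|X|\le|E\setminus F|+16\cdot8^{j-k}e_j, \tag{5.2}$$
$$|X|\le2|E\setminus F|+16(\Phi_j-\Phi_k+e_k). \tag{5.3}$$

*Proof.* Put $N=2^{j-k}$, $I_i=[i2^{-j},(i+1)2^{-j})$ and $w_i=|E\cap I_i|$. Call $i$ *empty* if $I_i\subset[0,4)\setminus F$. If $I_i$ meets $X$, then $i+N$ and $i+N+1$ are both empty. The sum of $w_i$ over empty indices is at most $|E\setminus F|$.

To prove (5.2), consider a maximal run $a,\dots,b$ of empty indices. The indices $i$ with $i+N$ and $i+N+1$ in this run are $a-N,\dots,b-N-1$. Their total weight exceeds that of the run by
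$$\sum_{i=a-N}^{a-1}w_i-\sum_{i=b-N}^{b}w_i\ \le\ Nw_{i'}-(N+1)w_{i''}\ \le\ N(N+1)\big(\sqrt{w_{i'}}-\sqrt{w_{i''}}\big)^2.$$
Here $w_{i'}$ is the largest term of the first sum and $w_{i''}$ is the smallest term of the second. The last inequality is equivalent to $(N\sqrt{w_{i'}}-(N+1)\sqrt{w_{i''}})^2\ge0$.

Let $x',x''$ be the midpoints of $I_{i'},I_{i''}$. Summing over runs gives
$$|X|\le|E\setminus F|+N(N+1)2^{-j}\sum_{\text{runs}}\big(\psi_j(x')-\psi_j(x'')\big)^2. \tag{5.4}$$
Since $i',i''\in[a-N,b]$, each real number lies in at most $N+1$ of the segments joining $x'$ to $x''$.

The difference $\Delta_l(x')-\Delta_l(x'')$ vanishes unless $x'$ and $x''$ lie in different dyadic intervals of length $2^{-l}$. A given interval occurs in this way at most $2(N+1)$ times, because the segment must contain one of its endpoints. Therefore
$$\sum_{\text{runs}}\big(\Delta_l(x')-\Delta_l(x'')\big)^2\le4(N+1)2^l\|\Delta_l\|_2^2.$$
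By Minkowski's inequality, the last term of (5.4) is at most $4N(N+1)^2e_j\le16N^3e_j$. This proves (5.2).

To prove (5.3), sum the inequality $w_i\le2w_{i+N}+2(\sqrt{w_i}-\sqrt{w_{i+N}})^2$ over those $i$ for which $i+N$ is empty. Writing $T$ for translation by $2^{-k}$, we get
$$|X|\le2|E\setminus F|+2\|\psi_j-T\psi_j\|_2^2.$$
For $l\le k$, the step function $\Delta_l$ satisfies $\|\Delta_l-T\Delta_l\|_2\le2\cdot2^{(l-k)/2}\|\Delta_l\|_2$. Together with (5.1), this gives
$$\|\psi_j-T\psi_j\|_2\le2\sqrt{\Phi_j-\Phi_k}+2\sqrt{e_k},$$
and (5.3) follows. ∎

### The patterns

Number the nodes of the infinite binary tree by $n\ge1$, with left child $2n$ and right child $2n+1$. Put $k_n=(n+1)!$ and $\rho_n=2^{-k_n}$. Then $\sum_{m>n}\rho_m\le\rho_n/8$.

To a path from the root, assign the sum of $\rho_n$ over the nodes $n$ where it turns right. Let $a_n$ be the value of the finite path ending at $n$. If two paths split at $m$, the value of the right one exceeds that of the left one by at least $\frac78\rho_m$.

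For $1\le r\le\infty$, let $\mathcal T_r$ be the set of nodes reached with at most $r$ right turns. Let $K_r$ be the set of values of infinite paths in $\mathcal T_r$. It is homeomorphic to the space of binary sequences with at most $r$ ones. Thus $K_\infty$ is a Cantor set, and $K_r^{(r)}=\{0\}$ for finite $r$.

### Embedding the tree

Fix $r$. Lemma 5.1 supplies tolerances $\tau_n=o(\rho_n)$ and a summable sequence $\varepsilon_n\geq0$ such that, for every compact $F\subset E$,
$$|\{x\in E:\operatorname{dist}(x+\rho_n,F)>\tau_n\}|\le C|E\setminus F|+\varepsilon_n. \tag{5.5}$$
We choose these as follows.

- If $r=\infty$, use (5.2) with $k=k_n$ and $j=k_n+m_n$. Here $m_n\to\infty$ so slowly that $\sum_n8^{m_n}e_{k_n+m_n}<\infty$. This is possible because $\sum_ne_{k_n+m}<\infty$ for each fixed $m$. In this case $C=1$.
- If $r<\infty$, use (5.3) with $k=k_n$ and $j=k_{n+1}$. In this case $C=2$ and $\tau_n=2\rho_n^{\,n+2}$.

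Consider assignments of points $b_m\in E$ to a node $n\in\mathcal T_r$ and its descendants in $\mathcal T_r$, subject to
$$b_{2m}=b_m,\qquad|b_{2m+1}-b_m-\rho_m|\le\tau_m\quad\text{if }2m+1\in\mathcal T_r. \tag{5.6}$$
Let $E_{n,h}$ be the set of values of $b_n$ that extend through $h$ further generations. These sets are compact and decrease with $h$, and $E_{n,0}=E$. By (5.5),
$$|E\setminus E_{n,h+1}|\le|E\setminus E_{2n,h}|+C|E\setminus E_{2n+1,h}|+\varepsilon_n,$$
where the last two terms are omitted if $2n+1\notin\mathcal T_r$.

The factor $C$ occurs only at right turns. Hence $|E\setminus E_{n,h}|$ is at most $C'$ times the sum of $\varepsilon_m$ over $n$ and its descendants, where $C'=1$ if $r=\infty$ and $C'=2^r$ otherwise.

Take $H$ large, and intersect the sets $E_{n,h}$ over all $h$ and all $n\in\mathcal T_r$ in the generation $2^H\le n<2^{H+1}$. The resulting compact set $E'$ satisfies
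$$|E'|\ge|E|-C'\sum_{m\ge2^H}\varepsilon_m>\frac{|E|}2>3\cdot2^H\rho_{2^H}.$$
We can therefore greedily choose points $b_n\in E'$ for the nodes of this generation, increasing with $n$ and spaced at least $3\rho_{2^H}$ apart. By compactness of $E$, these extend to an assignment satisfying (5.6) on all their descendants.

### Extending to a diffeomorphism

Fix a smooth function $\chi$ equal to 1 on $[-1/4,1/4]$ and to 0 outside $[-1/2,1/2]$. Put $\chi_m(x)=\chi((x-a_{2m+1})/\rho_m)$.

The values of paths through $2m+1$ lie within $\rho_m/8$ of $a_{2m+1}$. All other points of $K_\infty$ are at distance at least $\frac78\rho_m$ from $a_{2m+1}$. So on $K_\infty$, the function $\chi_m$ is the indicator of turning right at $m$. On the support of $\chi_m'$, the distance to $K_\infty$ lies in $[\rho_m/8,\rho_m/2]$. These supports are therefore pairwise disjoint.

Define
$$g_1(x)=x+\sum_{\substack{m\ge2^H\\2m+1\in\mathcal T_r}}(b_{2m+1}-b_m-\rho_m)\,\chi_m(x).$$
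The series converges uniformly. So does its derivative, by disjointness of the supports and because $\tau_m/\rho_m\to0$. If $H$ was chosen large enough, then $|g_1'-1|\le1/2$, so $g_1$ is a $C^1$ diffeomorphism. When $r<\infty$, the bound $\tau_m=2\rho_m^{m+2}$ makes every differentiated series converge uniformly, so $g_1$ is $C^\infty$.

For $n\in\mathcal T_r$ in the chosen generation, let $P_n\subset K_r$ be the set of values of paths through $n$. If $a\in P_n$, then telescoping gives
$$g_1(a)+b_n-a_n=\lim b_m\in E,$$
where the limit is taken along the path of $a$.

The convex hulls of the sets $g_1(P_n)$ are disjoint and ordered by $n$. They have left endpoints $a_n$ and lengths at most $2\rho_n$. Their translates by $b_n-a_n$ are thus also disjoint and in the same order. Since there are finitely many of them, some $C^\infty$ diffeomorphism $g_2$ of $\mathbb R$ performs all these translations. Then $g_2\circ g_1$ maps $K_r$ into $E$, which proves Theorem D. ∎

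## References

- [Bo] J. Bourgain, *Construction of sets of positive measure not containing an affine image of a given infinite structure*, Israel J. Math. 60 (1987).
- [BY] A. Burgin and C. H. Yip, *The Erdős similarity problem for polynomials and analytic maps*, arXiv:2611.19824.
- [Ei] S. J. Eigen, *Putting convergent sequences into measurable sets*, Studia Sci. Math. Hungar. 20 (1985).
- [Er] P. Erdős, *Problems*, Math. Balkanica 4 (1974), 203–204.
- [EKM] P. Erdős, K. Kunen and R. D. Mauldin, *Some additive properties of sets of real numbers*, Fund. Math. 113 (1981).
- [Fa] K. J. Falconer, *On a problem of Erdős on sequences and measurable sets*, Proc. Amer. Math. Soc. 90 (1984).
- [FY] J. M. Fraser and H. Yu, *Arithmetic patches, weak tangents, and dimension*, Bull. London Math. Soc. 50 (2018).
- [GLW] J. Gallagher, C.-K. Lai and E. Weber, *On a topological Erdős similarity problem*, arXiv:2207.03077.
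- [IKMRY] A. Iosevich, N. Kulkarni, N. Mora Cuéllar, I. Rojas Aravena and A. Yavicoli, *The Erdős similarity conjecture and Rajchman measures*, arXiv:2609.04456.
- [JX] K. Jiang and L. Xi, *The Erdős similarity problem for null sequences with adjacent ratios bounded below*, arXiv:2610.11449.
- [JLM] Y. Jung, C.-K. Lai and Y. Mooroogen, *Fifty years of the Erdős similarity conjecture*, arXiv:2412.11062.
- [K1] M. N. Kolountzakis, *Infinite patterns that can be avoided by measure*, Bull. London Math. Soc. 29 (1997).
- [K2] M. N. Kolountzakis, *Sets of full measure avoiding Cantor sets*, arXiv:2209.10823.
- [MS] M. Maxmud and V. Suomala, *On perturbations that preserve the connectivity properties in tree percolations*, arXiv:2607.01291.
- [MIKRY] N. Mora Cuéllar, A. Iosevich, N. Kulkarni, I. Rojas Aravena and A. Yavicoli, *The Erdős similarity conjecture for two-fold sumsets with a geometric summand*, arXiv:2607.03584.
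- [O] OpenAI, *The geometric case of the Erdős similarity conjecture*, preprint (2026), github.com/openai/math. See also the exposition by A. Iosevich and A. Yavicoli, arXiv:2611.02454.
- [Pa] J. Pawlikowski, *Every Sierpiński set is strongly meager*, Arch. Math. Logic 35 (1996).
- [SY] P. Shmerkin and A. Yavicoli, *Full measure universality for Cantor sets*, arXiv:2503.21079.
- [Sv] R. E. Svetic, *The Erdős similarity problem: a survey*, Real Anal. Exchange 26 (2000/01), 525–540.
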